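\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Exc}{Exc}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\allowdisplaybreaks

\title[Twisted maximum principle and regularity of polyconvex minimizers]{A twisted maximum principle and everywhere regularity for planar polyconvex functionals of the area element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $J_u$ be the area element of the graph of a map $u$ from a planar domain to $\R^N$. We prove that local minimizers of $\int\gamma(J_u)\,dx$ are smooth at every interior point, for all $N$ and for a class of convex functions $\gamma$ containing all powers $t^p$ with $p\geq 2$. In particular, the singular set in the partial regularity theorem of Fusco and Hutchinson for $\int |Du|^2+(\det Du)^2$ is empty. The gradient bound comes from twisting the flux in a scalar equation for $J_u$ by a positive function of $Du$.
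\end{abstract}
\maketitle

\section{Introduction and statement of the main results}
This paper proves full interior regularity, in two dimensions and any codimension, for minimizers of a family of polyconvex functionals. The family contains the model problem from nonlinear elasticity for which Fusco and Hutchinson \cite{FH2} obtained regularity almost everywhere. We assume nothing about the size of the data, the sign of the Jacobian, or the injectivity of the minimizer. The main estimate adapts the twisting method that Le \cite{Le} developed for singular Abreu equations.

\subsection{Everywhere regularity for polyconvex functionals of the area element}
Let $\Omega\subset\R^2$ be open and let $N\geq 2$. For $F\in\R^{N\times 2}$ with columns $F_1,F_2$, put
\[J(F)=\sqrt{\det(I+F^tF)}=\big(1+|F|^2+|F_1\wedge F_2|^2\big)^{1/2}.\]
Then $J_u:=J(Du)$ is the area element of the graph of $u:\Omega\to\R^N$. We study the functional
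\begin{equation}\label{Efun}
\int_\Omega\gamma(J_u)\,dx,
\end{equation}
where $\gamma\in C^\infty([1,\infty))$ satisfies, for some $K\geq 1$,
\begin{equation}\label{H}
\gamma(1)\geq \frac1K,\qquad \gamma'(t)\geq \frac tK,\qquad \frac1K\leq\frac{t\gamma''(t)}{\gamma'(t)}\leq K\quad\text{for all }t\geq 1.
\end{equation}
The first condition is only a normalization. The basic examples are $\gamma(t)=t^p$ with $p\geq2$. For $p=N=2$, the functional is, up to an additive constant,
\begin{equation}\label{FH}
\int_\Omega |Du|^2+(\det Du)^2\,dx.
\end{equation}
We call $u\in W^{1,2}_{\rm loc}(\Omega;\R^N)$ a {\it local minimizer} of \eqref{Efun} if $\gamma(J_u)\in L^1_{\rm loc}(\Omega)$ and $\int_B\gamma(J_u)\leq\int_B\gamma(J_v)$ for every disc $B\subset\subset\Omega$ and every $v\in u+W^{1,2}_0(B;\R^N)$.

The integrand in \eqref{Efun} is polyconvex, so minimizers with given boundary values exist by the method of Ball \cite{B1}. Deciding when minimizers of polyconvex energies are smooth is a long-standing problem; see \cite[Section 2.3]{B2}. For uniformly convex integrands, everywhere regularity is classical in two dimensions \cite{Mo}, and it holds in all dimensions for suitable functions of $|Du|$ \cite{Uh}. For strongly quasiconvex integrands of standard growth, Evans \cite{Ev} proved regularity outside a closed null set. De Filippis, Kristensen, Mingione and Strong \cite{DKMS} recently showed that this set has less than full Hausdorff dimension. It need not be empty even in the plane: Guerra and Tione \cite{GT3} have constructed a singular minimizer of a smooth strongly polyconvex functional in two dimensions. Everywhere regularity therefore requires additional structure.

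The model \eqref{FH} is not convex, and it does not have standard growth: its integrand is quadratic along rank-one matrices and grows quartically along conformal ones. Fusco and Hutchinson \cite{FH2} proved that its minimizers are continuous everywhere and smooth outside a closed null set; see \cite{FH1,CP} for related models. To our knowledge, it has remained open whether the exceptional set is empty, and even whether the gradient is locally bounded.

Our starting point is the following idea from \cite{Le}, which builds on a transformation of Kim, Le, Wang and Zhou \cite{KLWZ}. A solution of a linearized Monge--Amp\`ere equation, with uncontrolled second derivatives of the potential on its right-hand side, can become a subsolution when it is multiplied by a positive function of the gradient of the potential. This factor is normalized anew at each point. It is then harmless locally, and the growth argument behind the Harnack inequality survives. We do not use the theorem of \cite{Le} itself, but we find the same mechanism in \eqref{Efun}:
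\begin{enumerate}
\item For a smooth critical point, $\Div(A\,D\log J_u)=-2\sum_i\det D^2u^i$, where $A$ is built from the cofactor matrix of $I+Du^tDu$. The right-hand side has no sign and is not controlled by the energy.
\item (Twisting) If the flux $A\,D\log J_u$ is multiplied by $H(J_u)/(2+|Du|^2)$ for a suitable $H>0$, then its divergence becomes nonnegative. We normalize $H$ anew at each level of $J_u$ and obtain a growth lemma at that level.
\end{enumerate}
The resulting estimate is stable when $\gamma$ is truncated to linear growth, and this allows us to pass from smooth solutions to arbitrary minimizers.

\begin{thm}[Everywhere regularity of minimizers]\label{main}
Assume \eqref{H}, and let $u$ be a local minimizer of \eqref{Efun} in $\Omega\subset\R^2$.
\begin{enumerate}
\item[(i)] There is a constant $C$, depending only on $K$, such that for all $B_R(x_0)\subset\subset\Omega$,
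\begin{equation}\label{mainest}
\sup_{B_{R/2}(x_0)}J_u\leq C\Big(\frac1{R^2}\int_{B_R(x_0)}\gamma(J_u)\,dx\Big)^2.
\end{equation}
\item[(ii)] $u\in C^\infty(\Omega;\R^N)$, and $u$ is real analytic if $\gamma$ is.
\item[(iii)] If $\Omega=\R^2$ and $\liminf_{R\to\infty}R^{-2}\int_{B_R(0)}\gamma(J_u)\,dx<\infty$, then $u$ is affine.
\end{enumerate}
\end{thm}
Section \ref{main_sect} contains the proof.

\begin{rem}
By Theorem \ref{main}, every local minimizer of \eqref{FH} is real analytic. The same holds for $\int a|Du|^2+b(\det Du-c)^2$ with $a,b>0$ and $c\in\R$, because $\det Du$ is a null Lagrangian and $u$ can be multiplied by $\sqrt{b/a}$. Also, on a bounded domain, the Euler--Lagrange system of \eqref{Efun} has a solution that is smooth in the interior for every Dirichlet datum of finite energy. We make no claim about boundary regularity, or about energies that blow up as $\det Du\to0^+$.
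\end{rem}

\subsection{Regularity and rigidity of Lipschitz minimizers}
Without convexity, the step from a gradient bound to smoothness needs its own argument. We need this step for truncated and perturbed integrands, so we work in a larger class.

A function $g\in C^\infty(\R^2\times[1,\infty))$ is called {\it admissible} if $g_t>0$, $g_{tt}\geq0$, and $g$ and its derivatives of order at most two grow at most polynomially in $t$, locally uniformly in $x$. Every $\gamma$ satisfying \eqref{H} is admissible. A {\it Lipschitz minimizer for $g$} is a map $u\in W^{1,\infty}_{\rm loc}(\Omega;\R^N)$ whose energy $\int g(x,J_u)\,dx$ cannot be lowered by a compactly supported Lipschitz perturbation.

\begin{thm}[Smoothness and Liouville property of Lipschitz minimizers]\label{Lip}
Let $g$ be admissible, and let $u$ be a Lipschitz minimizer for $g$ in $\Omega\subset\R^2$.
\begin{enumerate}
\item[(i)] $u\in C^\infty(\Omega;\R^N)$.
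\item[(ii)] If $g=g(t)$, $\Omega=\R^2$ and $Du\in L^\infty(\R^2)$, then $u$ is affine.
\end{enumerate}
\end{thm}

\begin{rem}
The closest earlier work that we know is by Bauman, Owen and Phillips \cite{BOP}. They found maximum principles and a priori estimates for smooth, orientation-preserving critical points of $\int\frac12|Du|^2+h(\det Du)$ with $h$ singular at zero. For $\gamma(t)=t^2$ and $N=2$, Lemma \ref{MP} below is the counterpart of one of their maximum principles. For the area integrand $g=t$, Theorem \ref{Lip}(i) is known even for Lipschitz weak solutions \cite{HMT}. Planar energies that depend only on $\det Du$, and conformally invariant ones, are studied in \cite{GT1} and \cite{GT2}, respectively.
\end{rem}

Here is an outline of the proofs. For Theorem \ref{Lip}, we rescale around regular points at which $J_u$ is almost maximal. The maximum principle makes the limit affine on an open set, and a conservation law continues the affine map across any singular set. For Theorem \ref{main}, we truncate $\gamma$ so that the functional becomes a multiple of the area for steep graphs. A parametric minimizer of the truncated problem turns out to be a Lipschitz graph. It is then smooth, and the twisted estimate applies to it. Minimizers are not known to be unique, so we add a small perturbation that transfers the estimate to the given one.

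Section \ref{main_sect} derives Theorem \ref{main} from Theorem \ref{Lip}. Section \ref{Lip_sect} proves Theorem \ref{Lip}, using only the notation of Section \ref{main_sect}, the equations \eqref{EL}, and Lemma \ref{MP}.

\section{Gradient estimates and smoothness of minimizers}\label{main_sect}
For an admissible $g$, write
\[\sigma=g_t,\qquad \zeta=tg_t-g,\qquad \theta=tg_{tt}/g_t\geq0.\]
Along a map $u$, these functions are evaluated at $t=J=J_u$. We also write
\[G=I+Du^tDu,\qquad U=\cof G=J^2G^{-1},\qquad \tau=\tr G=2+|Du|^2,\qquad \ell=\log J.\]
The eigenvalues of $G$ are at least $1$ and their product is $J^2$. Hence
\begin{equation}\label{basic}
I\leq U\leq J^2I,\qquad U\leq\tau I,\qquad 2J\leq\tau\leq 2J^2.
\end{equation}
Suppose that $g=g(t)$. Since $\p J/\p F=JFG^{-1}$, the outer and inner variations of a Lipschitz minimizer give, in the sense of distributions,
\begin{equation}\label{EL}
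\Div\Big(\frac\sigma JU Du^i\Big)=0\quad(1\leq i\leq N),\qquad \Div\Big(\frac\sigma JU-\zeta I\Big)=0.
\end{equation}
For smooth maps, the second equation follows from the first.

\subsection{A priori gradient estimates}
We begin with a scalar equation for the area element.

\begin{lem}[Equation and maximum principle for $J$]\label{MP}
Let $g=g(t)$ be admissible, and let $u$ be a smooth solution of \eqref{EL}. Put $A=U+\theta(J^2I-U)\geq I$. Then
\begin{equation}\label{ids}
\Div U=A\,D\ell,\qquad \tr(UD^2u^i)=-\theta J^2D\ell\cdot Du^i,
\end{equation}
and
\begin{equation}\label{Jeq}
\Div(A\,D\ell)=-2\sum_{i=1}^N\det D^2u^i.
\end{equation}
If $J$ has a local maximum at a point, then $u$ is affine near that point.
\end{lem}
\begin{proof}
We have $D\zeta=\theta\sigma JD\ell$ and $D(\sigma/J)=(\theta-1)(\sigma/J)D\ell$. Inserting these in \eqref{EL} gives \eqref{ids}. For any smooth map,
\begin{equation}\label{divU}
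\Div U=\big(D_2u\cdot D_{12}u-D_1u\cdot D_{22}u,\ \ D_1u\cdot D_{12}u-D_2u\cdot D_{11}u\big),
\end{equation}
and taking the divergence gives \eqref{Jeq}.

For a symmetric $2\times2$ matrix $S$, we have
\[-2J^2\det S=\tr(USUS)-(\tr US)^2\geq|S|^2-(\tr US)^2.\]
Therefore
\[\Div(A\,D\ell)+\theta^2J^2|Du\,D\ell|^2\geq J^{-2}|D^2u|^2.\]
The second term can be viewed as a drift term with continuous coefficients. By the strong maximum principle, $\ell$ is constant near a local maximum point, and then $D^2u=0$ there.
\end{proof}

We next divide the flux by $\tau$. This reduces the size of the coefficients, and the new second derivative terms can be absorbed.

\begin{lem}[Twisted version of \eqref{Jeq}]\label{twist}
In the setting of Lemma \ref{MP}, the vector field $V=\tau^{-1}\Div U=\tau^{-1}A\,D\ell$ satisfies
\begin{equation}\label{tw}
\Div V\geq-\Big(\frac12+3\theta(1+\theta)J\Big)V\cdot D\ell.
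\end{equation}
\end{lem}
\begin{proof}
Fix a point. After orthogonal changes of coordinates in $\R^2$ and $\R^N$, we have $D_1u=\lambda e_1$ and $D_2u=\mu e_2$ there. Put $\alpha=1+\lambda^2$ and $\beta=1+\mu^2$. Then $U={\rm diag}(\beta,\alpha)$, $J^2=\alpha\beta$ and $\tau=\alpha+\beta$. For $i\geq3$, \eqref{ids} gives $\tr(UD^2u^i)=0$, so $\det D^2u^i\leq0$.

Let $a=D_{11}u^1$, $b=D_{22}u^1$ and $c=D_{12}u^2$. By \eqref{Jeq} and \eqref{divU},
\[\frac{\tau^2}2\Div V=-\tau\sum_i\det D^2u^i-\frac12\Div U\cdot D\tau\geq P_1+P_2,\]
where
\[P_1=\tau(c^2-ab)-(\mu c-\lambda b)(\lambda a+\mu c)=(\alpha+1)c^2-(\beta+1)ab+\lambda\mu c(b-a),\]
and $P_2$ is obtained from $P_1$ by exchanging $\lambda$ with $\mu$ and the indices $1$ and $2$, both upper and lower.

Put $p=\lambda a/\alpha$, $q=\mu c/\beta$, $s=p+q$ and $d=p-q$. Then $s=D_1\ell$. The second identity in \eqref{ids}, with $i=1$, reads $b=-\beta a/\alpha-\theta\beta\lambda s$. Thus
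\[-ab\geq\theta\alpha\beta ps,\qquad \lambda(b-a)=-\tau p-\theta\beta(\alpha-1)s.\]
It follows that
\begin{align*}
\frac{P_1}\beta&\geq-\tau pq+\theta s\big[\alpha(\beta+1)p-\beta(\alpha-1)q\big]\\
&=\frac\tau4(d^2-s^2)+\theta sd\Big(J^2+\frac{\alpha-\beta}2\Big)+\frac{\theta\tau}2s^2
\geq-\Big(\frac\tau4+\frac{9\theta^2J^4}{4\tau}\Big)s^2.
\end{align*}
In the last step, we minimized over $d$ and used $|\alpha-\beta|\leq J^2$. Now
\[V_1D_1\ell=\frac{\beta(1+\theta\lambda^2)}\tau s^2,\qquad \frac{J^4}{\tau^2}=\alpha\cdot\frac\beta\tau\cdot\frac{J^2}\tau\leq\frac{\alpha J}2,\qquad\theta\alpha\leq(1+\theta)(1+\theta\lambda^2).\]
Hence $2P_1/\tau^2\geq-\big(\frac12+\frac94\theta(1+\theta)J\big)V_1D_1\ell$. No ordering of $\lambda$ and $\mu$ was used, so the corresponding bound holds for $P_2$. Adding the two bounds proves \eqref{tw}.
\end{proof}

From now on in this section, $\gamma$ satisfies \eqref{H}. Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For an integer $k\geq2$, define the truncation $\gamma_k$ by
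\[\gamma_k=\gamma\quad\text{on }[1,k],\qquad(\log\gamma_k')'(t)=\chi(t-k)(\log\gamma')'(t).\]
Then $\gamma_k$ is admissible, $\gamma_k\leq\gamma$, and $\gamma_k$ is affine on $[k+1,\infty)$. Its function $\theta$ satisfies
\begin{equation}\label{thk}
0\leq\theta\leq K,\qquad\theta\geq1/K\ \text{ on }[1,k],\qquad\theta=0\ \text{ on }[k+1,\infty).
\end{equation}
Since $\gamma_k'(t)\geq\min\{t,k\}/K$ and $\gamma_k(1)\geq 1/K$, we also have
\begin{equation}\label{coer}
\gamma_k(t)\geq\frac{t\min\{t,k\}}{2K}.
\end{equation}

The next estimate is uniform in $k$, and it requires the equation only where $J$ is large. The iteration in its last step follows an idea of Domar \cite{Do} for subharmonic functions.

\begin{prop}[Gradient estimate in terms of the energy]\label{apriori}
There is $C_0=C_0(K)$ with the following property. Let $k>m\geq1$ be integers. Suppose that $u\in C^\infty(B_R(x_0);\R^N)$ satisfies \eqref{EL} with $g=\gamma_k$ in the open set $\{J>m\}$, and that
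\[\int_{B_R(x_0)}\gamma_k(J)\,dx\leq\Lambda R^2,\qquad m\geq C_0\Lambda^2.\]
Then $J(x_0)<m+1$.
\end{prop}
\begin{proof}
Constants in this proof depend only on $K$. Put $\hat J=\min\{J,k+1\}$. For integers $n$ with $m\leq n\leq k-1$, let
\[E_n=\int_{B_R(x_0)\cap\{n<\hat J\leq n+2\}}\gamma_k(J)\,dx,\qquad\text{so that}\quad\sum_nE_n\leq2\Lambda R^2.\]

{\it Step 1: A twisted energy inequality.} Let $\kappa=6K(1+K)$, and define
\[H_n(t)=\frac tn\,e^{\kappa(\min\{t,k+1\}-n)},\qquad\phi(t)=\min\{(t-n)^+,1\},\qquad\Theta=\phi H_n.\]
Note that $H_n(n)=1$. Let $\Theta'$ denote the right derivative. On $\{J>n\}$, \eqref{thk} gives
\begin{equation}\label{Th}
J\Theta'(J)\geq\big(1+6\theta(1+\theta)J\big)\Theta(J).
\end{equation}
By \eqref{basic}, $\tau^{-1}A\leq(1+\theta J/2)I$. Hence, on the same set,
\begin{equation}\label{Th2}
\Theta(J)\,\tau^{-1}A\leq J\Theta'(J)\,I.
\end{equation}
For $\eta\in C_c^\infty(B_R(x_0))$, put
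\[\mathcal I=\int_{\{J>n\}}\eta^2J\Theta'(J)\,\tau^{-1}A\,D\ell\cdot D\ell\,dx.\]
The field $V=\tau^{-1}\Div U$ is smooth in the whole disc, and the Lipschitz function $\eta^2\Theta(J)$ vanishes outside $\{J>n\}$. We multiply \eqref{tw} by this function and integrate by parts. Using \eqref{Th}, and then the Cauchy--Schwarz inequality with \eqref{Th2}, we obtain
\[\frac{\mathcal I}2\leq2\int|\eta|\,\Theta(J)\,|V\cdot D\eta|\,dx\leq2\,\mathcal I^{1/2}\Big(\int\Theta(J)|D\eta|^2dx\Big)^{1/2}.\]
On $\{n<J<n+1\}$ we have $\Theta'\geq1$ and $\theta\geq1/K$. The latter gives $\tau^{-1}A\geq J^2I/(K\tau)\geq I/(2K)$. Therefore
\begin{equation}\label{Cacc}
\int\eta^2|D\phi(J)|^2dx\leq Cn\int\Theta(J)|D\eta|^2dx.
\end{equation}

{\it Step 2: A growth lemma.} Let $B_r(x)\subset B_R(x_0)$. We claim that
\begin{equation}\label{growth}
\text{if }J(x)\geq n+1\text{ and }\hat J\leq n+2\text{ in }B_r(x),\quad\text{then}\quad r\leq C_1n^{-3/4}E_n^{1/2}.
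\end{equation}
Let $S=B_r(x)\cap\{J>n\}$. By \eqref{coer},
\[\int_SJ\,dx\leq\frac{2KE_n}n,\qquad|S|\leq\frac{2KE_n}{n^2}.\]
In $S$ we have $\Theta(J)\leq e^{2\kappa}J/n$. So \eqref{Cacc} gives $\int_{B_{r/2}(x)}|D\phi(J)|^2\leq Cr^{-2}E_n/n$.

For $s<r$, Lemma \ref{MP} shows that the maximum of $J$ over $\overline{B_s(x)}$, which exceeds $m$, is attained on the boundary. Thus $\phi(J)=1$ at some point of $\p B_s(x)$, and
\[1\leq\frac1{2\pi s}\int_{\p B_s(x)}\phi(J)^2+2\int_{\p B_s(x)}\phi(J)|D\phi(J)|.\]
Integrating over $r/4<s<r/2$, we find
\[\frac r4\leq\frac{C|S|}r+2|S|^{1/2}\|D\phi(J)\|_{L^2(B_{r/2}(x))}\leq\frac{CE_n}{r\,n^{3/2}}.\]
This proves \eqref{growth}.

{\it Step 3: Iteration.} Let $r_n=C_1n^{-3/4}E_n^{1/2}+2^{-n-1}R$. Since $\sum_{n\geq m}n^{-3/2}\leq3m^{-1/2}$, we have
\[\sum_{n=m}^{k-1}r_n\leq C_1(6\Lambda)^{1/2}m^{-1/4}R+\frac R2<R\]
if $C_0$ is large. Suppose that $J(x_0)\geq m+1$, and set $x_m=x_0$. Applying \eqref{growth} successively for $n=m,\dots,k-1$, we find points $x_{n+1}\in B_{r_n}(x_n)$ with $\hat J(x_{n+1})>n+2$. The last of these has $\hat J(x_k)>k+1$, which is impossible.
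\end{proof}

\subsection{Solvability of the truncated problems}
In this subsection and the next, $B=B_1(0)$.

\begin{prop}[Lipschitz minimizers for integrands that are affine at infinity]\label{exist}
Let $g$ be admissible, with $D_xg=0$ for $|x|$ large. Assume that there are constants $c_0>0$, $c_1\in\R$ and $T>1$ such that $g(x,t)=c_0t+c_1$ for all $x$ and all $t\geq T$. Then, for every $\varphi\in C^\infty(\overline B;\R^N)$, the functional $\int_Bg(x,J_w)\,dx$ attains its minimum over $\varphi+W^{1,2}_0(B;\R^N)$ at a Lipschitz map.
\end{prop}

We first solve a parametric problem. Subtracting a constant from $g$, we may assume that $c_1=0$. By convexity,
\[g\geq c_0t,\qquad\sigma_0\leq\sigma\leq c_0,\qquad\zeta\leq0,\]
where $\sigma_0>0$ is a constant. For $\xi\in\Lambda^2\R^{2+N}$, let $\xi_0$ be its $e_1\wedge e_2$ component, and define
\[\mathcal F(x,\xi)=\sup_{t\geq1}\big[\sigma(x,t)|\xi|-\zeta(x,t)\xi_0\big].\]
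Then $\mathcal F=\xi_0\,g(x,|\xi|/\xi_0)$ if $\xi_0>0$, and $\mathcal F=c_0|\xi|$ if $|\xi|\geq T\xi_0$. So $\mathcal F$ is convex and positively one-homogeneous in $\xi$, it is smooth for $\xi\neq0$, and $c_0|\xi|\leq\mathcal F\leq C|\xi|$.

For an oriented smooth Jordan curve $\Gamma\subset\R^d$, let $\mathcal C(\Gamma)$ be the set of maps $X\in W^{1,2}(B;\R^d)$ whose trace is a continuous, weakly monotone, orientation-preserving parametrization of $\Gamma$.

\begin{thm}[Parametric minimizers; Hildebrandt--von der Mosel \cite{HM1,HM2}]\label{HvdM}
Let $\mathcal F$ be continuous on $\R^d\times\Lambda^2\R^d$, convex and positively one-homogeneous in the second variable $\xi$, and bounded between two positive multiples of $|\xi|$. Then $\int_B\mathcal F(X,D_1X\wedge D_2X)$ has a minimizer $X$ in $\mathcal C(\Gamma)$ such that
\[|D_1X|=|D_2X|,\qquad D_1X\cdot D_2X=0\quad\text{a.e. in }B.\]
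Moreover, $X\in C(\overline B)\cap W^{1,q}_{\rm loc}(B)$ for some $q>2$.
\end{thm}

We recall the construction, which works in any codimension and respects the orientation. One adds $\e$ times the Dirichlet integral and minimizes under a three-point condition. Inner variations show that the minimizers are conformal, and they converge strongly along a sequence $\e\to0$. The limit is a quasiminimizer of the Dirichlet integral, which gives its continuity and higher integrability.

Let $\Gamma$ be the graph of $\varphi$ over the positively oriented circle $\p B$. Let $X=(y,z):\overline B\to\R^2\times\R^N$ be given by Theorem \ref{HvdM} for our integrand $\mathcal F(y,\xi)$. Write $\xi=D_1X\wedge D_2X$, so that $\xi_0=\det Dy$ and $|\xi|=|D_1X|^2$.

\begin{lem}[Maximum principle for almost horizontal linear functions]\label{saddle}
Let $v=e\cdot y+\nu\cdot z$, where $e\in\mathbb S^1$, $\nu\in\R^N$ and $|\nu|\leq1/(2T)$. For each $s\in\R$, every component of $\{v>s\}\subset\overline B$ or of $\{v<s\}\subset\overline B$ meets $\p B$.
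\end{lem}
\begin{proof}
Replacing $(e,\nu)$ by $(-e,-\nu)$ reduces the second case to the first. Suppose that a component $O$ of $\{v>s\}$ lies in $B$. Then $v=s$ on $\p O$. Choose $s'\in(s,\sup_Ov)$. For $\kappa>0$, define $\phi=(\exp(\kappa(v-s'))-1)^+$ in $O$ and $\phi=0$ elsewhere. This is a nonzero, bounded $W^{1,2}$ function with compact support in $B$.

Consider the variations $X+\e\phi\,(e,\nu)$. Where $\xi=0$ we have $DX=0$, and the integrand remains zero. Elsewhere it is differentiable at $\e=0$, with difference quotients bounded by $C(|DX|^2+|DX||D\phi|)$. Let $Z=\{|\xi|<T\xi_0\}$. By conformality, the first variation is
\begin{equation}\label{var}
\int_B\sigma Dv\cdot D\phi+\int_Z\Big(-\zeta\,e\cdot(\cof Dy)D\phi+\xi_0\,\phi\,e\cdot D_xg\Big)=0.
\end{equation}
Here the coefficients are evaluated at $(y,|\xi|/\xi_0)$ on $Z$, and $\sigma=c_0$ outside $Z$.

The matrices $\cof Dy$ and $Dz$ have operator norm at most $|\xi|^{1/2}$. Also $Dv=Dy^te+Dz^t\nu$ and $(\cof Dy)Dy^t=\xi_0I$. Thus, on $Z$,
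\[|\xi|^{1/2}|Dv|\geq e\cdot(\cof Dy)Dv\geq\xi_0-|\nu||\xi|\geq\frac{|\xi|}{2T}.\]
So the term containing $\zeta$ in \eqref{var} is nonnegative, and $\xi_0\leq|\xi|\leq4T^2|Dv|^2$ on $Z$. Consequently
\[\big(\kappa\sigma_0-4T^2\sup|D_xg|\big)\int_{O\cap\{v>s'\}}\exp(\kappa(v-s'))|Dv|^2\leq0.\]
For large $\kappa$ this forces $D\phi=0$, so $\phi=0$, a contradiction.
\end{proof}

The following lemma is a vector-valued variant of Rad\'o's classical results on saddle surfaces and on curves with a convex projection; see \cite{Ra}.

\begin{lem}[Graph property]\label{graph}
There is $\delta>0$ such that
\[\delta|z(p)-z(q)|\leq|y(p)-y(q)|\quad\text{for all }p,q\in\overline B.\]
\end{lem}
\begin{proof}
For $e\in\mathbb S^1$ and small $\nu$, the function $x\mapsto e\cdot x+\nu\cdot\varphi(x)$ on $\p B$ is $C^2$ close to a cosine. Choose $\delta\leq1/(2T)$ so that, whenever $|\nu|\leq\delta$, it has exactly two critical points, both nondegenerate, and its maximum point $b_\nu(e)$ satisfies $|b_\nu(e)-e|<1$. Its superlevel sets are then connected, and $b_\nu:\mathbb S^1\to\p B$ is continuous and has degree one.

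Suppose that the conclusion fails. By continuity, it fails for some $p,q\in B$. Let $\nu=\delta(z(p)-z(q))/|z(p)-z(q)|$, and put
\[v_e=e\cdot\Big(y-\frac{y(p)+y(q)}2\Big)+\nu\cdot\Big(z-\frac{z(p)+z(q)}2\Big),\qquad P_e=\{v_e>0\}\subset\overline B.\]
There is $c>0$ such that $v_e(p)=-v_e(q)\geq c$ for all $e\in\mathbb S^1$.

The set $P_e\cap\p B$ is connected, because $y:\p B\to\p B$ is weakly monotone. By Lemma \ref{saddle}, the relatively open set $P_e$ is therefore connected. By the same lemma, $q$ can be joined to $\p B$ within $\{v_e<0\}$, and hence to infinity within $\R^2\setminus P_e$. So no loop in $P_e$ winds around $q$.

Fix a value $\vartheta_0$ of $\arg(p-q)$. There is then a unique continuous branch $\vartheta_e$ of $\arg(\cdot-q)$ on $P_e$ with $\vartheta_e(p)=\vartheta_0$. A compact connected subset of $P_e$ containing $p$ also lies in $P_{e'}$ for $e'$ close to $e$, and $\vartheta_{e'}=\vartheta_e$ on it. Thus $\vartheta_e(x)$ is jointly continuous on $\{(e,x):x\in P_e\}$.

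By Lemma \ref{saddle}, $\max_{\p B}v_e\geq c$, and this maximum is attained where $y=b_\nu(e)$. Choose an orientation-preserving homeomorphism $\omega$ of $\p B$ that is uniformly close to $y|_{\p B}$, and put $a(e)=\omega^{-1}(b_\nu(e))$. Then $y(a(e))$ is uniformly close to $b_\nu(e)$, so $a(e)\in P_e$ for all $e$. It follows that $e\mapsto\vartheta_e(a(e))$ is a continuous branch of $\arg(a(e)-q)$ on $\mathbb S^1$. This is impossible, since $a:\mathbb S^1\to\p B$ has degree one and $q\in B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
The map $y$ has degree one at each point of $B$, so $y(\overline B)\supset\overline B$. By Lemma \ref{graph}, $z=w\circ y$ for a Lipschitz map $w$ on $y(\overline B)$, and $w=\varphi$ on $\p B$.

Since $X\in W^{1,q}_{\rm loc}$ with $q>2$, it is differentiable a.e., $y$ maps null sets to null sets, and the area formula holds for $y$. Hence, for a.e.\ $x\in B$, the map $w$ is differentiable at $x$, and $X$ is differentiable with $\xi_0\neq0$ at every point of $y^{-1}(x)$. This compact set is then finite, and the signs of $\xi_0$ on it add up to $1$. So it contains a point where $\xi_0>0$. At such a point, the chain rule gives $|\xi|=\xi_0J_w(x)$, and thus $\mathcal F(y,\xi)=\xi_0\,g(x,J_w(x))$. As $\mathcal F$ and $g$ are nonnegative, the area formula yields
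\[\int_Bg(x,J_w)\,dx\leq\int_B\mathcal F(y,\xi).\]
If $\tilde w\in\varphi+W^{1,2}_0$, then $x\mapsto(x,\tilde w(x))$ belongs to $\mathcal C(\Gamma)$. Therefore the right-hand side is at most $\int_Bg(x,J_{\tilde w})\,dx$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
(i) Replacing $u$ by $u(x_0+Rx)/R$, we may assume that $B_R(x_0)=B$. Let
\[E=\int_B\gamma(J_u)\,dx,\qquad m_0=\lceil256C_0E^2\rceil+1.\]
Since $E\geq\pi/K$, we have $m_0\leq C(K)E^2$.

Let $v$ be any Lipschitz minimizer for $\gamma$ in $B$ with $\int_B\gamma(J_v)\leq E$. It is smooth by Theorem \ref{Lip}. For $x\in B_{1/2}(0)$, apply Proposition \ref{apriori} in $B_{1/4}(x)$, with $\Lambda=16E$, $m=m_0-1$, and $k$ larger than both $m$ and $\sup_{B_{1/4}(x)}J_v$. This gives
\begin{equation}\label{vbound}
J_v<m_0\quad\text{in }B_{1/2}(0).
\end{equation}

Fix nonnegative functions $\eta\in C_c^\infty(B_{1/2}(0))$ and $\psi\in C_c^\infty((m_0,\infty))$, and define the bounded functional
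\[\mathcal P(w)=\int_B\eta(x)\psi(J_w)\,dx.\]
It suffices to show that $\mathcal P(u)=0$. Indeed, as $\eta$ and $\psi$ are arbitrary, this implies $J_u\leq m_0$ a.e.\ in $B_{1/2}(0)$.

{\it Step 1: The approximating problems.} Choose an integer $m_1$ with ${\rm supp}\,\psi\subset(m_0,m_1)$. Since $\gamma',\gamma''>0$, there is $\e_1\in(0,1)$ such that
\[g_{k,\e}(x,t)=\gamma_k(t)-\e\eta(x)\psi(t)\]
is admissible for all $k>m_1$ and $0<\e\leq\e_1$. These integrands satisfy the hypotheses of Proposition \ref{exist} with $T=k+1$.

The function $\gamma_k(J(F))$ grows at most quadratically in $F$. So mollifying $u$ gives $\varphi_k\in C^\infty(\overline B;\R^N)$ with
\[\|\varphi_k-u\|_{W^{1,2}(B)}+\Big|\int_B\big(\gamma_k(J_{\varphi_k})-\gamma_k(J_u)\big)dx\Big|+|\mathcal P(\varphi_k)-\mathcal P(u)|\leq\frac1k.\]
Let $w_{k,\e}$ be the minimizer given by Proposition \ref{exist} for $g_{k,\e}$ and $\varphi_k$. Comparing it with $\varphi_k$, we find
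\begin{equation}\label{comp}
\int_B\gamma_k(J_{w_{k,\e}})\,dx\leq E+\e\big(\mathcal P(w_{k,\e})-\mathcal P(u)\big)+\frac1k.
\end{equation}
In particular, these energies are bounded independently of $k$ and $\e$.

By Theorem \ref{Lip}, $w_{k,\e}$ is smooth in $B$. It satisfies \eqref{EL} with $g=\gamma_k$ in $\{J>m_1\}$, where the perturbation vanishes. Hence, by Proposition \ref{apriori}, for each $\rho<1$ there is an integer $m(\rho)$ such that
\begin{equation}\label{unif}
J_{w_{k,\e}}\leq m(\rho)\quad\text{in }B_\rho(0),\quad\text{for all }k\geq m(\rho)\text{ and }\e\leq\e_1.
\end{equation}

{\it Step 2: The limit $k\to\infty$.} We claim that, for fixed $\e$,
\begin{equation}\label{low}
\liminf_{k\to\infty}\int_B\gamma_k(J_{w_{k,\e}})\,dx\geq E.
\end{equation}
Take a subsequence that realizes the lower limit. By \eqref{coer} and $|F|\leq J(F)$, the gradients $Dw_{k,\e}$ are equi-integrable in $B$. So a further subsequence converges weakly in $W^{1,1}(B)$ to some $w\in u+W^{1,1}_0(B)$. By \eqref{unif}, it also converges weakly$^\ast$ in $W^{1,\infty}_{\rm loc}(B)$, and $\gamma_k(J_{w_{k,\e}})=\gamma(J_{w_{k,\e}})$ in $B_\rho(0)$ for large $k$.

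We use the lower semicontinuity of polyconvex integrals in $B_\rho(0)$ and let $\rho\to1$. This shows that $\int_B\gamma(J_w)$ is at most the left-hand side of \eqref{low}. Since $\gamma(t)\geq t^2/(2K)$, it follows that $w\in u+W^{1,2}_0(B)$. The minimality of $u$ now gives \eqref{low}.

Combining \eqref{comp} and \eqref{low}, we obtain
\[\liminf_{k\to\infty}\mathcal P(w_{k,\e})\geq\mathcal P(u)\quad\text{for every }\e\in(0,\e_1].\]

{\it Step 3: The limit $\e\to0$.} Choose $\e_j\to0$ and $k_j\to\infty$ so that $v_j=w_{k_j,\e_j}$ satisfies $\mathcal P(v_j)\geq\mathcal P(u)-1/j$. The integrands $g_{k_j,\e_j}$ converge to $\gamma$ locally uniformly. By \eqref{unif} and Lemma \ref{compact} below, a subsequence of $v_j-v_j(0)$ converges in $W^{1,2}_{\rm loc}(B)$ to a Lipschitz minimizer $v$ for $\gamma$. By \eqref{comp} and Fatou's lemma, $\int_B\gamma(J_v)\leq E$. Thus \eqref{vbound} holds, and
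\[0\leq\mathcal P(u)\leq\lim_{j\to\infty}\mathcal P(v_j)=\mathcal P(v)=0.\]
This proves \eqref{mainest}.

(ii) By (i), $u$ is a Lipschitz minimizer for $\gamma$, so it is smooth by Theorem \ref{Lip}(i). Smooth solutions of analytic elliptic systems are analytic \cite[Chapter 6]{Mo}.

(iii) By (i), $Du$ is bounded on $\R^2$, and Theorem \ref{Lip}(ii) applies.
\end{proof}

\section{Regularity and rigidity of Lipschitz minimizers}\label{Lip_sect}
We turn to Theorem \ref{Lip}. Write $M(F)=(F,F_1\wedge F_2)$. For an admissible $g$, we have
\[g(x,J(F))=\hat g(x,M(F)),\qquad\hat g(x,M):=g\big(x,\sqrt{1+|M|^2}\big).\]
Since $g_t>0$ and $g_{tt}\geq0$, the Hessian $D^2_M\hat g$ is positive definite. Hence $g(x,J(F))$ satisfies the strict Legendre--Hadamard condition, and it is strictly convex in each column of $F$. With $(Du)_{x,r}$ denoting the mean of $Du$ over $B_r(x)$, define the excess
\[\Exc(u;x,r)=\frac1{\pi r^2}\int_{B_r(x)}|Du-(Du)_{x,r}|^2.\]

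\subsection{Compactness and regularity under small excess}
The two results of this subsection are standard consequences of strict polyconvexity.

\begin{lem}[Compactness]\label{compact}
Let $g_j$ and $g$ be admissible, with $g_j\to g$ locally uniformly. Let $u_j$ be Lipschitz minimizers for $g_j$ that are bounded in $W^{1,\infty}_{\rm loc}(\Omega)$. Then a subsequence converges, locally uniformly and in $W^{1,2}_{\rm loc}(\Omega)$, to a Lipschitz minimizer for $g$.
\end{lem}
\begin{proof}
Along a subsequence, $u_j\to u$ locally uniformly and $M(Du_j)\to M(Du)$ weakly$^\ast$ in $L^\infty_{\rm loc}$. Let $\Omega'\subset\subset\Omega$ be open. Since $\hat g$ is uniformly convex in $M$ on bounded sets,
\begin{equation}\label{lsc}
\int_{\Omega'}g_j(x,J_{u_j})\geq\int_{\Omega'}g(x,J_u)+c\int_{\Omega'}|Du_j-Du|^2-o(1).
\end{equation}
Let $v-u$ be Lipschitz with compact support in $\Omega'$. Take $\eta\in C_c^\infty(\Omega';[0,1])$ equal to $1$ near this support, and compare $u_j$ with $\eta v+(1-\eta)u_j$. For large $j$, the gradient of this competitor has a bound that does not depend on $\eta$. Hence
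\[\limsup_{j\to\infty}\int_{\Omega'}g_j(x,J_{u_j})\leq\int_{\Omega'}g(x,J_v)+C|\Omega'\cap\{\eta<1\}|.\]
The last term can be made arbitrarily small. Together with \eqref{lsc}, this shows that $u$ is a Lipschitz minimizer. The choice $v=u$ gives the strong convergence.
\end{proof}

We will use the partial regularity theorem of Evans \cite{Ev} and Giaquinta--Modica \cite{GM} in the following form. Let $q\geq2$, and let $f(x,F)$ be a $C^2$ integrand such that
\begin{gather}
f\geq c|F|^q-C,\qquad|f|+|D_xf|\leq C(1+|F|^q),\qquad|D_F^2f|\leq C(1+|F|^{q-2}),\label{gr}\\
\int\big[f(x_0,F+D\phi)-f(x_0,F)\big]dx\geq c\int\big(|D\phi|^2+|D\phi|^q\big)dx\label{qc}
\end{gather}
for all $x_0$, all $F$ and all $\phi\in C_c^\infty$. Let $u$ minimize $\int f(x,Du)$ under compactly supported $W^{1,q}$ perturbations, and assume that $|Du|\leq L$. Then $Du$ is H\"older continuous near every point $x$ at which $\liminf_{r\to0}\Exc(u;x,r)=0$. If $f=f(F)$, there are moreover positive constants $\bar\e,\alpha_0,C$, depending only on $f$ and $L$, such that $\Exc(u;x,r)\leq\bar\e$ implies $\Exc(u;x,\rho)\leq C(\rho/r)^{2\alpha_0}$ for all $\rho\leq r$.

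\begin{prop}[Regularity under small excess]\label{epsreg}
Let $u$ be a Lipschitz minimizer for an admissible $g$ in $\Omega$, with $|Du|\leq L$.
\begin{enumerate}
\item[(i)] If $\liminf_{r\to0}\Exc(u;x,r)=0$, then $u$ is smooth near $x$.
\item[(ii)] If $g=g(t)$, there are positive constants $\e_0,\alpha_0,C$, depending only on $g,L,N$, with the following property. If $B_r(x)\subset\subset\Omega$ and $\Exc(u;x,r)\leq\e_0$, then $u$ is smooth in $B_{r/2}(x)$ and $[Du]_{C^{\alpha_0}(B_{r/2}(x))}\leq Cr^{-\alpha_0}$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $L\geq1$ and that $\Omega$ is bounded. Put
\[f(x,F)=g(x,J(F))+h(F),\qquad h(F)=\big((|F|^2-L^2)^+\big)^{q/2},\]
where $q\geq6$ is so large that \eqref{gr} holds. Since $h\geq0$ and $h(Du)=0$, the map $u$ minimizes $\int f$ under smooth compactly supported perturbations. By density, it does so under $W^{1,q}$ ones.

We check \eqref{qc}. The minors are null Lagrangians. So the left-hand side of \eqref{qc} is the integral of the sum of two nonnegative first-order Taylor remainders: that of $\hat g(x_0,\cdot)$ between $M(F)$ and $M(F+P)$, and that of $h$ between $F$ and $F+P$, where $P=D\phi$. Let $s=\max\{|F|,|F+P|\}\geq|P|/2$. If $s\leq4L$, the first remainder is at least $c|P|^2$. If $s>4L$, a quarter of the segment $[F,F+P]$ lies in $\{|\cdot|\geq s/2\}$, where $D^2h\geq cs^{q-2}I$. The second remainder is then at least $cs^{q-2}|P|^2$. In both cases the sum is at least $c(|P|^2+|P|^q)$.

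The theorem quoted above and Campanato's criterion now give the H\"older continuity of $Du$ in (i) and (ii). The Euler--Lagrange system for $g$ is smooth and satisfies the strict Legendre--Hadamard condition, so difference quotients and Schauder estimates give smoothness.
\end{proof}

\subsection{Continuation from a half-plane}
Lemma \ref{MP} applies only where $u$ is already smooth. The next result takes its place at singular points.

\begin{prop}[Rigidity at the maximal area element]\label{half}
Let $g=g(t)$ be admissible, and let $u$ be a Lipschitz minimizer for $g$ in $\R^2$. Assume that $u(x)=F_\ast x$ for $x_2<0$, and that $J_u\leq J_\ast:=J(F_\ast)$ a.e.\ in $\R^2$. Then $u(x)=F_\ast x$ in $\R^2$.
\end{prop}
\begin{proof}
Let $w(x)=u(x)-F_\ast x$. The bound on $J_u$ shows that $Dw$ is bounded.

{\it Step 1: The case $D_1w=0$.} Let $W(F)=g(J(F))$. Here $w=w(x_2)$, and the first equation in \eqref{EL} says that $(\p W/\p F_2)(F_\ast e_1,F_\ast e_2+w'(x_2))$ is constant. Since $W$ is strictly convex in $F_2$, the derivative $w'$ is constant. Hence $w=0$.

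{\it Step 2: A conservation law with a sign.} The matrix field $S=(\sigma/J)U-\zeta I$ is divergence free by \eqref{EL}. Let $S^\ast$ be its value at $F_\ast$. We have $U_{22}=1+|D_1u|^2\leq J^2$, and
\[S_{22}=\Psi(J,U_{22}),\qquad\text{where}\quad\Psi(t,s)=\frac{sg'(t)}t-tg'(t)+g(t).\]
For $1\leq s\leq t^2$,
\[\Psi_t(t,s)=\frac{(s-t^2)g''(t)}t-\frac{sg'(t)}{t^2}<0.\]
Put $b=g'(J_\ast)/J_\ast>0$ and $p=F_\ast e_1$. Since $J\leq J_\ast$, we obtain
\[S_{22}\geq\Psi(J_\ast,U_{22})=S_{22}^\ast+2b\,p\cdot D_1w+b|D_1w|^2.\]
Consequently, the vector field
\[Y=\big(S_{21}-S^\ast_{21}+2b\,p\cdot D_2w,\ \ S_{22}-S^\ast_{22}-2b\,p\cdot D_1w\big)\]
satisfies
\[\Div Y=0,\qquad|Y|\leq C|Dw|,\qquad Y_2\geq b|D_1w|^2.\]
In particular, $Y=0$ for $x_2<0$.

{\it Step 3: Conclusion.} Fix $h>0$, and let $\eta_j(x_1)=\min\{1,(j+1-|x_1|)^+\}$. Since $Y$ vanishes for $x_2<0$, we can test $\Div Y=0$ with $\eta_j(x_1)(h-x_2)^+$. This gives
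\begin{equation}\label{strip}
b\int_{(-j,j)\times(0,h)}|D_1w|^2dx\leq Ch\int_{\{j<|x_1|<j+1\}\times(0,h)}|Dw|\,dx.
\end{equation}
The right-hand side is bounded in $j$, so $D_1w\in L^2(\R\times(0,h))$ for every $h$.

By Lemma \ref{compact}, along a subsequence, the minimizers $F_\ast x+w(x\pm je_1)$ converge in $W^{1,2}_{\rm loc}(\R^2)$ to minimizers $F_\ast x+w^\pm(x)$. These satisfy $D_1w^\pm=0$, and $w^\pm=0$ for $x_2<0$. By Step 1, $w^\pm=0$. So the right-hand side of \eqref{strip} tends to zero along the subsequence. Thus $D_1w=0$, and Step 1 gives $w=0$.
\end{proof}

\subsection{Proof of Theorem \ref{Lip}}
\begin{proof}[Proof of Theorem \ref{Lip}]
We prove (ii) first. Let $L=\|Du\|_{L^\infty(\R^2)}$ and $J_\ast=\|J_u\|_{L^\infty(\R^2)}$, and let $\e_0$ be as in Proposition \ref{epsreg}(ii). Suppose that $u$ is not affine.

Choose Lebesgue points $x_j$ of $Du$ with $J_u(x_j)\to J_\ast$. The function $r\mapsto\Exc(u;x_j,r)$ is continuous and tends to zero as $r\to0$. It cannot stay below $\e_0$ for all $r$, since Proposition \ref{epsreg}(ii) would then make $Du$ constant. So there is $r_j>0$ with $\Exc(u;x_j,r_j)=\e_0$.

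By Lemma \ref{compact}, a subsequence of the maps $r_j^{-1}(u(x_j+r_jx)-u(x_j))$ converges in $W^{1,2}_{\rm loc}(\R^2)$ to a Lipschitz minimizer $v$ with
\[|Dv|\leq L,\qquad J_v\leq J_\ast\ \text{ a.e.},\qquad\Exc(v;0,1)=\e_0.\]
By Proposition \ref{epsreg}(ii), $v$ is smooth in $B_{1/2}(0)$ and the gradients converge uniformly there. Hence $J_v(0)=J_\ast$. By Lemma \ref{MP}, $v(x)=F_\ast x$ near $0$ for some $F_\ast$ with $J(F_\ast)=J_\ast$.

Let $B_\rho(0)$ be the largest disc centered at $0$ on which $v(x)=F_\ast x$. Since $\Exc(v;0,1)>0$, we have $\rho<1$. If $v$ is smooth near a point of $\p B_\rho(0)$, then $J_v$ equals its maximum $J_\ast$ at that point, and Lemma \ref{MP} gives $v(x)=F_\ast x$ nearby. By the maximality of $\rho$, there is therefore a point $\bar x\in\p B_\rho(0)$ near which $v$ is not smooth. By Proposition \ref{epsreg}(ii),
\[\Exc(v;\bar x,r)>\e_0\quad\text{for all }r>0.\]
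Apply Lemma \ref{compact} to $r^{-1}(v(\bar x+rx)-v(\bar x))$ along a sequence $r\to0$. The limit $\bar v$ is a Lipschitz minimizer in $\R^2$ with $J_{\bar v}\leq J_\ast$ a.e.\ and $\Exc(\bar v;0,1)\geq\e_0$. It equals $F_\ast x$ on the half-plane $\{x\cdot\bar x<0\}$. After a rotation, this contradicts Proposition \ref{half}, and (ii) is proved.

For (i), fix $x_0\in\Omega$. The map $r^{-1}(u(x_0+rx)-u(x_0))$ is a Lipschitz minimizer for $g(x_0+rx,t)$. By Lemma \ref{compact}, along a sequence $r\to0$, these maps converge in $W^{1,2}_{\rm loc}(\R^2)$ to a Lipschitz minimizer for $g(x_0,t)$ with bounded gradient. By (ii), the limit is affine. Hence $\liminf_{r\to0}\Exc(u;x_0,r)=0$, and Proposition \ref{epsreg}(i) shows that $u$ is smooth near $x_0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B1} J. M. Ball, Convexity conditions and existence theorems in nonlinear elasticity. {\it Arch. Rational Mech. Anal.} {\bf 63} (1977), 337--403.
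\bibitem{B2} J. M. Ball, Some open problems in elasticity. In {\it Geometry, mechanics, and dynamics}, Springer, New York, 2002, 3--59.
\bibitem{BOP} P. Bauman, N. C. Owen and D. Phillips, Maximum principles and a priori estimates for a class of problems from nonlinear elasticity. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 8} (1991), 119--157.
\bibitem{CP} M. Carozza and A. Passarelli di Napoli, Model problems from nonlinear elasticity: partial regularity results. {\it ESAIM Control Optim. Calc. Var.} {\bf 13} (2007), 120--134.
\bibitem{DKMS} C. De Filippis, J. Kristensen, G. Mingione and A. Strong, The singular set of minima of multiple integrals. arXiv:2609.11546.
\bibitem{Do} Y. Domar, On the existence of a largest subharmonic minorant of a given function. {\it Ark. Mat.} {\bf 3} (1957), 429--440.
\bibitem{Ev} L. C. Evans, Quasiconvexity and partial regularity in the calculus of variations. {\it Arch. Rational Mech. Anal.} {\bf 95} (1986), 227--252.
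\bibitem{FH1} N. Fusco and J. E. Hutchinson, Partial regularity in problems motivated by nonlinear elasticity. {\it SIAM J. Math. Anal.} {\bf 22} (1991), 1516--1551.
\bibitem{FH2} N. Fusco and J. E. Hutchinson, Partial regularity and everywhere continuity for a model problem from non-linear elasticity. {\it J. Austral. Math. Soc. Ser. A} {\bf 57} (1994).
\bibitem{GM} M. Giaquinta and G. Modica, Partial regularity of minimizers of quasiconvex integrals. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 3} (1986), 185--208.
\bibitem{GT1} A. Guerra and R. Tione, Regularity and compactness for critical points of degenerate polyconvex energies. arXiv:2401.16315.
\bibitem{GT2} A. Guerra and R. Tione, Stationary points of conformally invariant polyconvex energies. arXiv:2606.10586.
\bibitem{GT3} A. Guerra and R. Tione, A singular minimizer of a smooth strongly polyconvex functional in two dimensions. arXiv:2609.32404.
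\bibitem{HM1} S. Hildebrandt and H. von der Mosel, On two-dimensional parametric variational problems. {\it Calc. Var. Partial Differential Equations} {\bf 9} (1999), 249--267.
\bibitem{HM2} S. Hildebrandt and H. von der Mosel, Plateau's problem for parametric double integrals. I. Existence and regularity in the interior. {\it Comm. Pure Appl. Math.} {\bf 56} (2003), 926--955.
\bibitem{HMT} J. Hirsch, C. Mooney and R. Tione, On the Lawson--Osserman conjecture. Preprint, 2023.
\bibitem{KLWZ} Y. H. Kim, N. Q. Le, L. Wang and B. Zhou, Singular Abreu equations and linearized Monge--Amp\`ere equations with drifts. {\it J. Eur. Math. Soc.}, doi:10.4171/JEMS/1548.
\bibitem{Le} N. Q. Le, Twisted Harnack inequality and approximation of variational problems with a convexity constraint by singular Abreu equations. {\it Adv. Math.} {\bf 434} (2023).
\bibitem{Mo} C. B. Morrey, Jr., {\it Multiple integrals in the calculus of variations}. Springer, New York, 1966.
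\bibitem{Ra} T. Rad\'o, {\it On the problem of Plateau}. Springer, Berlin, 1933.
\bibitem{Uh} K. Uhlenbeck, Regularity for a class of non-linear elliptic systems. {\it Acta Math.} {\bf 138} (1977), 219--240.
\end{thebibliography}
\end{document}
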